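# Strict Convexity of the Surface Tension for Rough Potentials of Linear Growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider scalar and vector valued gradient fields on $\mathbb Z^d$, $d\ge2$, with a non-convex finite range potential $W$. We prove that at low temperature the surface tension exists, is $C^\infty$, and is uniformly convex near every tilt at which $W$ is locally $C^2$ and exceeds its tangent plane by a multiple of $\min(|z|^2,|z|)$. Away from that tilt, $W$ need only be measurable. It may grow linearly and may take the value $+\infty$. The theorem of Adams, Kotecký and Müller and its later extensions require at least five derivatives everywhere and a quadratic lower bound. For coercive scalar nearest neighbour potentials of class $C^2$, our condition is also necessary. The proof is a self-contained renormalisation group argument in which large fields are controlled by mixtures of shifted Gaussian weights.

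## 1. Introduction

We pursue two aims. One is to determine for which potentials, and at which tilts, the surface tension of a gradient model is uniformly convex at low temperature. The other is to set up a renormalisation group for interactions that have neither derivatives nor Gaussian tails.

A gradient model assigns the energy $\sum_xW(\nabla\varphi(x))$ to a lattice field $\varphi$. Real fields describe interfaces, and vector valued fields describe displacements in a crystal. The surface tension $\sigma_\beta(u)$ is the free energy per site at inverse temperature $\beta$ and mean slope $u$.

For uniformly convex $W$, convexity and strict convexity of $\sigma_\beta$ were proved in [FS97] and [DGI00], and $C^2$ regularity in [AW19]. Non-convex perturbations at high temperature are treated in [CDM09, CD12]. At intermediate temperatures, non-convexity can cause phase coexistence [BK07]. Representations of $e^{-W}$ as a mixture give fluctuation bounds and scaling limits for certain even potentials [BS11, BrS12, Ye18, BCS26]. Some of these potentials grow sub-quadratically, but the results concern zero tilt.

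The low temperature problem was first solved by Adams, Kotecký and Müller [AKM16]. They treat scalar fields in $d=2,3$ and smooth potentials that lie above almost all of their quadratic Taylor polynomial. Adams, Buchholz, Kotecký and Müller [ABKM19] extended this to all $d\ge2$, vector valued fields and finite range interactions. They assume that $W\in C^{r}$ for some $r\ge5$, that its derivatives of orders $3,\dots,r$ grow like $e^{o(|z|^2)}$, and that
$$W(z)-W(0)-DW(0)z\ge\omega|z|^2\quad\text{for all }z. \tag{1.1}$$
Their conclusion is uniform convexity near $u=0$ on tori of side $L^N$. Hilger [Hil20] proved convergence as $N\to\infty$ without passing to a subsequence. Adams and Koller [AK23] identified the covariance of the scaling limit in terms of the Hessian of $\sigma_\beta$. Both papers keep the smoothness assumption and (1.1). To our knowledge, these are the strongest low temperature results available.

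Theorem 2.2 below replaces $|z|^2$ in (1.1) by $\min(|z|^2,|z|)$. It asks for two derivatives near one point and none elsewhere. The limit is taken along all tori, and it is $C^\infty$ even when $W$ is discontinuous. Proposition 2.3 shows that, for coercive $C^2$ potentials in the scalar nearest neighbour case, the new lower bound cannot be weakened.

As for the second aim, we use the polymer formalism of Brydges and Yau [BY90] and Brydges [Bry09]. The Taylor seminorms, the distinction between small and large polymers, and the tuning of the Gaussian measure come from these works and from [AKM16]. Weights designed to reproduce themselves under Gaussian integration appear in [ABKM19]. Finite range decomposition by Chebyshev polynomials is due to Bauerschmidt [Bau13]. Infinite volume flows for gradient models appear in [Dim09, Hil20]. The new ingredients are a norm based on mixtures of shifted weights and a renormalisation step that exponentiates only affine terms.

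Section 2 states the results and Section 3 outlines the proof. Section 4 formulates the main steps and deduces the perturbative theorem from them. The steps are proved in Sections 5–8 and two appendices. We do not study Gibbs measures or scaling limits.

## 2. Setting and Results

### 2.1. Setup

Fix $d\ge2$, $m\ge1$, and a finite set $Y\subset\mathbb Z^d\setminus\{0\}$ containing $e_1,\dots,e_d$. Let $\mathbb T=(\mathbb Z/n\mathbb Z)^d$, with the maximum distance. For $\varphi:\mathbb T\to\mathbb R^m$ put
$$\nabla_y\varphi(x)=\varphi(x+y)-\varphi(x),\qquad \nabla\varphi(x)=(\nabla_y\varphi(x))_{y\in Y}\in\mathcal G:=(\mathbb R^m)^Y .$$
Every finite range interaction that is invariant under adding constants to $\varphi$ is a function of $\nabla\varphi(x)$ for a suitable $Y$. For a tilt $u\in\mathbb R^{m\times d}$ write $\bar u=(uy)_{y\in Y}\in\mathcal G$. For $z\in\mathcal G$ write $z^\circ=(z_{e_1},\dots,z_{e_d})\in\mathbb R^{m\times d}$.

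For a Borel function $f$ on $\mathcal G$ let
$$Z_n(f)=\int\prod_{x\in\mathbb T}f(\nabla\varphi(x))\prod_{x\ne0}d\varphi(x),\qquad\varphi(0)=0 .$$
Integrating over fields of mean zero instead would change $Z_n$ only by a power of $n$. The surface tension of a Borel potential $W:\mathcal G\to\mathbb R\cup\{+\infty\}$ is
$$\sigma_\beta(u)=-\lim_{n\to\infty}\frac1{\beta n^d}\log Z_n\big(e^{-\beta W(\bar u+\cdot)}\big).$$

### 2.2. Main results

Let $\mathcal Q$ be a positive definite quadratic form on $\mathcal G$ and let $g=e^{-\mathcal Q/2}$. For $a>0$ let $\mathbf E_a$ be the Banach space of real Borel functions on $\mathcal G$ with the norm
$$\|f\|_{(a)}=\sup_z|f(z)|\,e^{a|z|}.$$
The perturbative part of the finite volume surface tension at tilt $v$ is
$$\varsigma_n(f,v)=-n^{-d}\log\frac{Z_n(f(\bar v+\cdot))}{Z_n(g(\bar v+\cdot))}.$$

**Theorem 2.1.** *For every $\mathcal Q$ and $a>0$ there are positive constants $\rho,r,n_0,C_0,C_1,\dots$ such that the following holds for $\|f-g\|_{(a)}<\rho$, $|v|<r$ and $n\ge n_0$.*

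1. *The quantity $\varsigma_n(f,v)$ is well defined and has a limit $\varsigma(f,v)$, with $|\varsigma_n-\varsigma|\le C_0/n$.*
2. *Both $\varsigma_n$ and $\varsigma$ are $C^\infty$ in $f\in\mathbf E_a$, and their derivatives of order $j\ge1$ are bounded by $C_j$.*
3. *The limit $\varsigma$ is $C^\infty$ in $v$, and $|D_v^j\varsigma(f,v)|\le C_j\|f-g\|_{(a)}$ for $j\ge1$.*

Parts 1 and 2 contain the main theorem of [AKM16]. To see this, take $\mathcal Q(z)=|z|^2$, $v=0$ and $f=g(1+\mathcal K_u)$. The norm $\|\cdot\|_\zeta$ used there satisfies $\|g\mathcal K\|_{(1)}\le C\|\mathcal K\|_\zeta$ for $\zeta\ge2$. Part 3 does not follow from part 2, because translations do not act continuously on $\mathbf E_a$.

Call a tilt $u$ **stable** if $W$ is finite and $C^2$ near $\bar u$ and, for some $\omega>0$,
$$W_u(z):=W(\bar u+z)-W(\bar u)-DW(\bar u)z\ \ge\ \omega\min(|z|^2,|z|)\quad\text{for all }z\in\mathcal G. \tag{2.1}$$

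**Theorem 2.2 (Strict convexity of the surface tension).** *Let $W:\mathcal G\to\mathbb R\cup\{+\infty\}$ be Borel. The set of stable tilts is open. For every compact set $U$ of stable tilts there are $\beta_0,c>0$ and a neighbourhood of $U$ on which, for all $\beta\ge\beta_0$, the surface tension exists, is $C^\infty$, and satisfies*
$$D^2\sigma_\beta(u)(v,v)\ge c|v|^2 .$$
*Moreover, $D^2\sigma_\beta(u)(v,v)\to D^2W(\bar u)(\bar v,\bar v)$ as $\beta\to\infty$, uniformly for $u\in U$ and $|v|\le1$.*

For example, $u=0$ is stable for $W(z)=\sum_i\big(\sqrt{1+z_i^2}-\cos z_i\big)$. This potential is non-convex and violates (1.1). A stable tilt $u$ also remains stable when one adds to $W$ any Borel function with values in $[0,\infty]$ that vanishes near $\bar u$. Thus jumps and hard constraints are allowed.

**Proposition 2.3 (Necessity of stability).** *Let $m=1$ and $Y=\{e_1,\dots,e_d\}$. Let $W\in C^2(\mathbb R^d)$ satisfy $\liminf_{|z|\to\infty}W(z)/|z|>0$. For $u\in\mathbb R^d$ the following are equivalent.*

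- *(a) The tilt $u$ is stable.*
- *(b) There are $c>0$ and a ball around $u$ on which, for all large $\beta$, the surface tension exists and $\sigma_\beta-c|\cdot|^2$ is convex.*
- *(c) The convex envelope $W^{**}$ is uniformly convex near $u$.*

### 2.3. Proofs of the low temperature statements

**Proof of Theorem 2.2, given Theorem 2.1.** Let $u_0$ be stable and put $\mathcal Q=D^2W(\bar u_0)$. By (2.1), $\mathcal Q(z)\ge2\omega|z|^2$. By continuity of $D^2W$, there is $t>0$ such that $W_u(z)\ge\frac\omega2|z|^2$ for $|z|\le t$ and $u$ near $u_0$. For $|z|\ge t$ we use
$$W_u(z)=W_{u_0}(z+\bar u-\bar u_0)+o(1)(1+|z|)\qquad(u\to u_0),$$
which holds uniformly in $z$. So (2.1) holds near $u_0$ with a common constant $\omega'$.

Put $f_{\beta,u}(z)=\exp\{-\beta W_u(z/\sqrt\beta)\}$. Then
$$0\le f_{\beta,u}(z)\le\exp\{-\omega'\min(|z|^2,\sqrt\beta|z|)\}.$$
Also $f_{\beta,u}\to g$ locally uniformly as $(\beta,u)\to(\infty,u_0)$. Hence $\|f_{\beta,u}-g\|_{(1)}\to0$.

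Rescale $\varphi$ by $\sqrt\beta$ and use $\sum_x\nabla\varphi(x)=0$. For $(\beta,u)$ near $(\infty,u_0)$ and $|v|<r$ this gives
$$\sigma_\beta\Big(u+\frac v{\sqrt\beta}\Big)=W(\bar u)+\frac{DW(\bar u)\bar v}{\sqrt\beta}+\frac{\frac12\mathcal Q(\bar v)+\varsigma(f_{\beta,u},v)}\beta+c_\beta ,$$
where $c_\beta$ is the Gaussian free energy. By part 3 of Theorem 2.1, $\sigma_\beta$ is $C^\infty$ near $u$ and
$$|D^2\sigma_\beta(u)(v,v)-\mathcal Q(\bar v)|\le C_2\|f_{\beta,u}-g\|_{(1)}|v|^2 .$$
The claims follow by compactness of $U$. ∎

**Proof of Proposition 2.3.** Theorem 2.2 gives (a)⇒(b).

For (b)⇒(c) we show that $\sigma_\beta\to W^{**}$ at each point $u'$ of the ball. By Jensen's inequality, $H(\varphi):=\sum_xW(u'+\nabla\varphi(x))\ge n^dW^{**}(u')$. Integration along a spanning tree gives $\int e^{-H}\le e^{Cn^d}$. Thus
$$\sigma_\beta(u')\ge(1-1/\beta)W^{**}(u')-C/\beta .$$
Conversely, let $\psi\in C_c^\infty((0,1)^d)$ and restrict the integral to fields within distance $\delta$ of $n\psi(x/n)$. Letting $n\to\infty$, then $\beta\to\infty$, then $\delta\to0$, we obtain
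$$\limsup_{\beta\to\infty}\sigma_\beta(u')\le\int_{(0,1)^d}W(u'+D\psi).$$
The infimum of the right side over $\psi$ is the quasiconvex envelope of $W$ at $u'$. For scalar fields it equals $W^{**}(u')$ [Dac08, Chapters 5 and 6].

Finally assume (c), and let $\tau$ be a subgradient of $W^{**}$ at $u$. Then for some $\omega>0$,
$$W(u+z)\ge W^{**}(u+z)\ge W^{**}(u)+\tau\cdot z+\omega\min(|z|^2,|z|).$$
Suppose $W(u)>W^{**}(u)$. By continuity, $W(u+z)\ge W^{**}(u)+\gamma+\tau\cdot z$ for all $z$ and some $\gamma>0$. This contradicts the definition of $W^{**}$. So $W(u)=W^{**}(u)$, hence $\tau=DW(u)$, and (2.1) follows. ∎

## 3. The Strategy of the Proof

We write the Gaussian field as a sum of independent fields with ranges of order $L^k$ and integrate them one at a time. After $k$ steps the integrand is the partition function of a polymer gas with activity $K_k$. Three difficulties shape the argument.

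**Heavy tails.** If $f$ decays only exponentially, the Mayer function $f/g-1$ grows almost as fast as $1/g$. No weight of the form $e^{(1-\zeta)\mathcal Q/2}$ with $\zeta>0$ bounds it. Instead we dominate $f$ by translates $g(\cdot-s)$ with exponentially small coefficients. The ratio $g(z-s)/g(z)$ is the exponential of an affine function, so it can be integrated exactly on every scale (Lemma 5.2). The resulting weights leave no room for an additional factor $e^{\varepsilon|\nabla\varphi|^2}$. We therefore extract only affine terms from $K_k$ and leave its quadratic part inside the polymer gas.

**Tuning.** The quadratic part of $K_k$ does not contract. We make it tend to zero by changing the Gaussian measure by a quadratic form $q$. Our norms depend on $q$, so we never differentiate in $q$. Schauder's theorem provides a suitable value. We then perturb the initial activity with $q$ held fixed. The perturbed flow is controlled up to scale $k$ for perturbations of size $k^{-5}$, while scale $k$ contributes only $O(L^{-dk})$ to the free energy. Cauchy's inequalities then bound all derivatives.

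**Roughness.** The first integration makes the activities smooth in the direction of every gradient field. A change of tilt is such a direction on each polymer that does not wind around the torus. The remaining polymers have exponentially small total activity.

## 4. Detailed Setting of the Main Steps

Fix $\mathcal Q$ and $a$. Constants $C,c$ depend only on $d,m,Y,\mathcal Q,a$. Constants $C_L,c_L$ may also depend on a large integer $L$. No constant depends on $n$, $k$ or $q$. Put $\ell_k=L^k$ for $k\ge0$ and $\ell_{-1}=1$.

### 4.1. Finite range decomposition

Let $q$ be a real quadratic form on $\mathbb R^{m\times d}$ with $|q(z^\circ)|\le\frac14\mathcal Q(z)$. Put
$$\mathcal Q_q(z)=\mathcal Q(z)+q(z^\circ),\qquad g_q=e^{-\mathcal Q_q/2}.$$
From now on $\mathcal G$ carries the scalar product for which $|z|^2=\mathcal Q_q(z)$. Only the norms $\|\cdot\|_{(a)}$ keep their original meaning. Fix $\alpha>0$, independent of $q$, so small that
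$$\|\mathcal K\|_*:=\sup_z|\mathcal K(z)|\,e^{-|z|^2/2+3\alpha|z|}\le\|g_q\mathcal K\|_{(a/2)} .$$

For $\mathcal G$-valued fields, $(\cdot,\cdot)$ denotes the $\ell^2$ scalar product and $|\cdot|_1$ the $\ell^1$ norm. Let $\Pi$ be the orthogonal projection onto the fields of the form $\nabla\varphi$.

**Proposition 4.1.** *There are a constant $R$ independent of $L$, and translation invariant symmetric operators $\Gamma_k$ and $\mathscr C_k$, $k\ge-1$, with the following properties. Here $P_k:=\Gamma_k^2$.*

1. *The $\Gamma_k$ act on $\mathcal G$-valued fields and commute with each other and with $\Pi$. They satisfy $0<\Gamma_{k+1}\le\Gamma_k\le\Gamma_{-1}=1$.*
2. *For $p\in[-\pi,\pi]^d$ their symbols satisfy*
$$c\le(1+\ell_k^2|p|^2)^{d+1}\,\hat\Gamma_k(p)\le C,\qquad \|\hat\Gamma_k(p)^{-1}-1\|\le C\ell_k|p|\ \text{ if }\ell_k|p|\le1 .$$
3. *We have $\mathscr C_k\ge0$, $\mathscr C_{-1}\ge c$, and $\nabla\mathscr C_k\nabla^*=(P_k-P_{k+1})\Pi$.*
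4. *The operators $\Gamma_k$, $P_k$ and $\nabla\mathscr C_{k-1}\nabla^*$ have range at most $(R-3)\ell_k$. The kernels of $\Gamma_k$ and $\mathscr C_k$ are periodisations of kernels on $\mathbb Z^d$ that are independent of $n$ and continuous in $q$.*

The proof is in Appendix A.

Let $n\ge n_0:=10R$, and let $N$ be the largest integer with $10R\ell_N\le n$. Take independent centred Gaussian fields $\xi_{-1},\dots,\xi_N$ such that $\xi_k$ has covariance $\mathscr C_k$ for $k<N$ and $\nabla\xi_N$ has covariance $P_N\Pi$. Then $\nabla\sum_k\xi_k$ has covariance $\Pi$. This is the law of $\nabla\varphi$ under the weight $\prod_xg_q(\nabla\varphi(x))$. Write $(\mathbb E_kF)(\varphi)=\mathbb E\,F(\varphi+\xi_k)$.

### 4.2. Polymers, polymer functionals and norms

A **$k$-polymer** is a nonempty set $X\subset\mathbb T$ in which any two points are joined by a chain with steps of length at most $R\ell_k$. A family of $k$-polymers is **compatible** if their mutual distances exceed $R\ell_k$.

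For any set $X$ let $X^{(k)}$ be its $\ell_k$-neighbourhood, and put $|X|_k=\ell_k^{-d}\,\#X^{(k)}$. By Appendix B, a $k$-polymer with $0\le k<N$ satisfies
$$\operatorname{diam}X\le C\ell_k|X|_k,\qquad|X|_{k+1}\le C(1+|X|_k/L). \tag{4.1}$$

Call such a polymer **small** if $|X|_k\le\sqrt L$, and **large** otherwise. For large $L$, a small polymer does not wind around the torus. It therefore has a lexicographically first point $x_X$. Define the **label** of $X$ by $\operatorname{lab}X=\{x_X\}$ if $X$ is small, and $\operatorname{lab}X=X$ if $X$ is large. In both cases $X^{(k)}\subset(\operatorname{lab}X)^{(k+1)}$.

A **polymer functional** $K$ on scale $k$ assigns to each $k$-polymer $X$ a complex $C^3$ function $K(X,\varphi)$ that depends only on $\nabla\varphi|_{X^{(k)}}$. We require covariance under all translations of $\mathbb T$. Put
$$\Xi_k(K)=\sum_{\mathcal X\text{ compatible}}\ \prod_{X\in\mathcal X}K(X),$$
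where the empty family contributes $1$.

For a positive definite operator $\Gamma$ and $V\subset\mathbb T$ define
$$\|\eta\|^2_{V,\Gamma}=\sup_{\operatorname{supp}j\subset V}\big[2(j,\eta)-(j,\Gamma j)\big]=\min\big\{(\eta',\Gamma^{-1}\eta'):\eta'=\eta\text{ on }V\big\}. \tag{4.2}$$
Abbreviate $\|\eta\|_{k,X}=\|\eta\|_{X^{(k)},\Gamma_k}$, and put
$$|F|_{k,X,\varphi}=\sum_{i=0}^3\frac1{i!}\sup\big\{|D^iF(\varphi)(\dot\varphi_1,\dots,\dot\varphi_i)|:\|\nabla\dot\varphi_l\|_{k,X}\le1\big\}.$$
By the Leibniz rule, this seminorm is submultiplicative.

A **slip** for $X$ is a field $s$ with values in the lattice $(\mathbb Z^m)^Y\subset\mathcal G$ and support in $X^{(k)}$. Its weight is
$$w_k^\theta(X,s,\varphi)=\exp\Big\{(s,\nabla\varphi)-\tfrac12(s,P_ks)+\tfrac\theta2\|\nabla\varphi-P_ks\|^2_{k,X}-\alpha(1-\theta)|s|_1\Big\}.$$
The weight increases with $\theta$. Put $\theta_{-1}=\theta_0=\frac18$ and, for $k\ge0$,
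$$\delta_k=\tfrac18(k+2)^{-2},\qquad\theta_{k+1}=\theta_k+\delta_k .$$
Then $\theta_k\le\frac14$ for all $k$. Write $w_k=w_k^{\theta_k}$, and define
$$\|F\|_{k,X}=\inf\Big\{\sum_sc_s:\ c_s\ge0,\ \ |F|_{k,X,\varphi}\le\sum_sc_s\,w_k(X,s,\varphi)\text{ for all }\varphi\Big\},$$
$$\|K\|_k=(\ell_k/n)^d\sum_X\mathsf A^{|X|_k}\|K(X)\|_{k,X}.$$
Here $\mathsf A=4\varkappa$, and $\varkappa$ is the constant of Lemma 5.2, which does not depend on $L$. The polymer functionals with $\|K\|_k<\infty$ form a complex Banach space $\mathbf M_k$; see Section 5.

### 4.3. Definition of the renormalisation transformation

Let $0\le k<N$ and $K\in\mathbf M_k$. Write $G_X=\mathbb E_kK(X)$ and define
$$F_x(\varphi)=\sum_{X\text{ small},\ x_X=x}\big(G_X(0)+DG_X(0)\varphi\big),\qquad\lambda_k(K)=F_0(0).$$
A translation invariant linear functional that vanishes on constant fields is zero. Hence $\sum_xF_x(\varphi)=n^d\lambda_k(K)$.

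For a $(k+1)$-polymer $U$ put
$$\mathbf T_k(K)(U)=\sum_{(\nu,\mathcal X)}\ \prod_x\frac{(-F_x)^{\nu_x}}{\nu_x!}\ \ \mathbb E_k\prod_{X\in\mathcal X}K(X). \tag{4.3}$$
The sum runs over $\nu\in\mathbb N_0^{\mathbb T}$ and compatible families $\mathcal X$ of $k$-polymers such that
$$\operatorname{supp}\nu\cup\bigcup_{X\in\mathcal X}\operatorname{lab}X=U .$$

**Proposition 4.2.** $\ \mathbb E_k\,\Xi_k(K)=e^{n^d\lambda_k(K)}\,\Xi_{k+1}(\mathbf T_k(K))$.

*Proof.* Expanding $\prod_xe^{-F_x}\cdot\mathbb E_k\Xi_k(K)$ gives the terms of (4.3), summed over all pairs $(\nu,\mathcal X)$. Split the set $\operatorname{supp}\nu\cup\bigcup\operatorname{lab}X$ into a compatible family of $(k+1)$-polymers $U_i$. Each label lies in one $U_i$, and then $X^{(k)}\subset U_i^{(k+1)}$. These neighbourhoods are more than $(R-2)\ell_{k+1}$ apart. So polymers attached to different $U_i$ are automatically compatible, and $\mathbb E_k$ factorises over $i$. ∎

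### 4.4. Key properties of the renormalisation transformation

The next two propositions hold for $L$ large and $0\le k<N$. Once they are proved, we fix $L$.

**Proposition 4.3 (Smoothness).** *The map $\mathbf T_k$ is holomorphic from $\{\|K\|_k<c_L\delta_k\}$ to $\mathbf M_{k+1}$, and $\mathbf T_k(0)=0$. On this ball, $\mathbf N_k=\mathbf T_k-D\mathbf T_k(0)$ satisfies*
$$\|\mathbf N_k(K)-\mathbf N_k(K')\|_{k+1}\le C_L\delta_k^{-2}(\|K\|_k+\|K'\|_k)\,\|K-K'\|_k .$$
*Also $|\lambda_k(K)|\le\ell_k^{-d}\|K\|_k$.*

For a quadratic form $q'$ on $\mathbb R^{m\times d}$, let $h_{q'}$ be the polymer functional with $h_{q'}(\{x\},\varphi)=\frac12q'(\nabla\varphi(x)^\circ)$ that vanishes on all other polymers.

**Proposition 4.4 (Linearisation).** *There are linear maps $\mathbf B_k$ and $\mathbf C_k$ such that*
$$D\mathbf T_k(0)K=h_{\mathbf B_kK}+\mathbf C_kK,\qquad|\mathbf B_kK|\le C\|K\|_k,\qquad\|\mathbf C_kK\|_{k+1}\le\tfrac18\|K\|_k .$$
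*Moreover $\mathbf B_kh_{q'}=q'$ and $\mathbf C_kh_{q'}=0$. On every scale $k\le N$ we have $\|h_{q'}\|_k\le C|q'|$.*

The first and last integrations need separate statements. For a complex Borel function $\mathcal K$ on $\mathcal G$ and a $0$-polymer $X$ put
$$I(\mathcal K,v)(X)=\mathbb E_{-1}\prod_{x\in X}\mathcal K(\bar v+\nabla\varphi(x)).$$
By the finite range property,
$$\mathbb E_{-1}\prod_{x\in\mathbb T}\big(1+\mathcal K(\bar v+\nabla\varphi(x))\big)=\Xi_0(I(\mathcal K,v)).$$

**Proposition 4.5.** *Let $\|\mathcal K\|_*<c$ and $|v|<c$.*

1. *The functional $I(\mathcal K,v)\in\mathbf M_0$ is holomorphic in $\mathcal K$, and $\|I(\mathcal K,v)\|_0\le C\|\mathcal K\|_*$. Polymers with at least two sites contribute at most $C\|\mathcal K\|_*^2$ to this norm.*
2. *There is $\tilde I(\mathcal K,v)\in\mathbf M_0$ with $\|I-\tilde I\|_0\le Ce^{-cn}$ which is $C^\infty$ in $v$ and satisfies $\|D_v^j\tilde I\|_0\le C_j\|\mathcal K\|_*$.*
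3. *If $K\in\mathbf M_N$ and $\|K\|_N\le1$, then $|(\mathbb E_N\Xi_N(K))(0)-1|\le C_L\|K\|_N$.*

### 4.5. Fine tuning of the initial conditions

Put
$$c_q=1-\tfrac12\mathbb E\,q(\nabla\xi_{-1}(0)^\circ),\qquad\mathcal K_{q,f}=c_qf/g_q-1 .$$
In Sections 4.5 and 4.6, constants may depend on the fixed $L$.

**Theorem 4.6.** *Let $f$ be real and let $\varepsilon=\|f-g\|_{(a/2)}$ be sufficiently small. There are a real form $q$ with $|q|\le C\varepsilon$ and a number $\lambda$, both independent of $n$, with the following properties. We have $\|\mathcal K_{q,f}\|_*\le C\varepsilon$. With $K_0=I(\mathcal K_{q,f},0)$, the function*
$$\mathcal F_n(K)=n^{-d}\log\big(\mathbb E_N\cdots\mathbb E_0\,\Xi_0(K)\big)(0)$$
*has a holomorphic branch on $\{\|K-K_0\|_0<c(\log n)^{-5}\}$ that is real for real $K$. On this ball $\|D^j\mathcal F_n\|\le C_j$, and $|\mathcal F_n(K_0)-\lambda|\le Cn^{-d}$.*

### 4.6. Proof of Theorem 2.1

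**Step 1. Recentring.** For $|v_0|<r$ put $\tilde f(z)=f(\bar v_0+z)\,g(z)/g(\bar v_0+z)$. If $r$ is small, $f\mapsto\tilde f$ is a bounded linear map from $\mathbf E_a$ to $\mathbf E_{a/2}$ that fixes $g$. The factor $g(z)/g(\bar v_0+z)$ is the exponential of an affine function. Hence $\varsigma_n(f,v_0+v)=\varsigma_n(\tilde f,v)$. It therefore suffices to work at $v_0=0$, with $\varepsilon=\|f-g\|_{(a/2)}$ small.

Take $q$ from Theorem 4.6. For $f'$ close to $f$ and $v$ small,
$$\varsigma_n(f',v)=\tfrac12q(v)+\log c_q-n^{-d}\log\frac{Z_n(g_q)}{Z_n(g)}-\mathcal F_n\big(I(\mathcal K_{q,f'},v)\big). \tag{4.4}$$
This is valid whenever the argument of $\mathcal F_n$ lies in the ball of Theorem 4.6. In particular $Z_n(f)>0$.

**Step 2. Parts 1 and 2.** Let $\mathscr A_q=\nabla^*\nabla$, with the adjoint taken with respect to $\mathcal Q_q$. The third term of (4.4) equals
$$\frac1{2n^d}\sum_{p\ne0}\log\frac{\det\hat{\mathscr A}_q(p)}{\det\hat{\mathscr A}_0(p)} .$$
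The summand is bounded and its gradient is $O(1/|p|)$. Since $d\ge2$, this Riemann sum converges with error $O(1/n)$. This proves part 1.

Differentiate (4.4) in $f'$ at $f'=f$, with $q$ fixed. Theorem 4.6 and Proposition 4.5 give the bounds on $\varsigma_n$ in part 2. Uniform convergence, together with uniform bounds on all derivatives, implies locally uniform convergence of all derivatives. So the bounds pass to $\varsigma$.

**Step 3. Part 3.** Fix $j\ge1$ and a small tilt $b\ne0$. Let $\Delta_b^j$ be the $j$-th difference in $v$ with step $b$. Choose $n=\lceil|b|^{-j-1}\rceil$.

For $|v|\le j|b|$, both $I(\mathcal K_{q,f},v)$ and $\tilde I(\mathcal K_{q,f},v)$ lie within $C_j|b|$ of $K_0$. For small $b$ this distance is less than $c(\log n)^{-5}$. So (4.4) applies, and replacing $I$ by $\tilde I$ changes it by at most $Ce^{-cn}$. After this replacement, the $j$-th derivative in $v$ is bounded by $C_j\varepsilon$. With part 1 we conclude that
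$$|\Delta_b^j\varsigma(f,0)|\le C_j\varepsilon|b|^j+C_j|b|^{j+1}.$$

By Step 1 this holds at every base point $v_0$, with uniform constants. The case $j=1$ shows that $\varsigma(f,\cdot)$ is Lipschitz. Letting $b\to0$ shows that each distributional directional derivative of order $j$ is bounded by $C_j\varepsilon$. By polarisation, the same holds for all partial derivatives. This proves part 3. ∎

## 5. Properties of the Norms

**Lemma 5.1.** *Let $-1\le k\le N$, $\theta\le\frac14$ and $X,X'\subset\mathbb T$.*

1. *The seminorm $\|\eta\|_{V,\Gamma}$ increases with $V$ and decreases with $\Gamma$.*
2. *If $\operatorname{dist}(X,X')>R\ell_k$, then $\|\eta\|^2_{k,X\cup X'}=\|\eta\|^2_{k,X}+\|\eta\|^2_{k,X'}$. If in addition $s,s'$ are slips for $X,X'$, then*
$$w_k^\theta(X,s,\varphi)\,w_k^\theta(X',s',\varphi)=w_k^\theta(X\cup X',s+s',\varphi).$$
3. *For $x\in X^{(k)}$ we have $|\eta(x)|\le C\ell_k^{-d/2}\|\eta\|_{k,X}$. For every field $s$,*
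$$\|P_ks\|^2_{k,X}\le(s,P_ks)\le C\ell_k^{-d}|s|_1^2 .$$
4. *Let $V$ be the $R\ell_k$-neighbourhood of $X$. Then $\#V\le C\ell_k^d|X|_k$ and*
$$\|\Gamma_k\eta\|^2_{k,X}\le(1_V\eta,\Gamma_k1_V\eta)\le\sum_{x\in V}|\eta(x)|^2 .$$
5. *We have $w_k^\theta(X,s,\varphi)\le\exp\frac12(\nabla\varphi,P_k^{-1}\nabla\varphi)$.*

*Proof.* Parts 1 and 2 follow from (4.2) and the finite range of $\Gamma_k$ and $P_k$.

The symbol bound shows that the kernels of $\Gamma_k$ and $P_k$ are $O(\ell_k^{-d})$. Testing (4.2) with $j$ supported at $x$ gives the first bound in part 3. The second uses $P_k\Gamma_k^{-1}P_k\le P_k$.

For part 4, the field $\Gamma_k(1_V\eta)$ agrees with $\Gamma_k\eta$ on $X^{(k)}$. The set $V$ is covered by boundedly many translates of $X^{(k)}$.

For part 5, bound $\theta\|\cdot\|^2_{k,X}$ by $(\cdot,P_k^{-1}\cdot)$ and expand the square. ∎

By part 5, convergence in $\|\cdot\|_{k,X}$ implies convergence in $C^3_{\rm loc}$. The norm is countably subadditive, so absolutely convergent series converge. Hence $\mathbf M_k$ is complete.

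In the rest of this section we set $\Gamma_{N+1}=P_{N+1}=0$. Put $\Gamma_k'=\frac12(\Gamma_k+\Gamma_{k+1})$ and
$$\tilde w_k(X,s,\varphi)=\exp\Big\{(s,\nabla\varphi)-\tfrac12(s,P_{k+1}s)+\tfrac{\theta_k}2\|\nabla\varphi-P_{k+1}s\|^2_{X^{(k)},\Gamma_k'}-\alpha(1-\theta_k)|s|_1\Big\}.$$
Since $\Gamma_k'\ge\Gamma_{k+1}$, Lemma 5.1 gives
$$\tilde w_k(X,s,0)\le1,\qquad\tilde w_k(X,s,\varphi)\le w_{k+1}^{\theta_k}(U,s,\varphi)\quad\text{if }k<N,\ X^{(k)}\subset U^{(k+1)}. \tag{5.1}$$

**Lemma 5.2.** *There is $\varkappa\ge1$, independent of $L$, such that for $-1\le k\le N$,*
$$\mathbb E_kw_k(X,s,\cdot)\le\varkappa^{|X|_k}\,\tilde w_k(X,s,\cdot).$$

*Proof.* Write $\theta=\theta_k$, $\eta=\nabla\varphi$ and $\zeta=\nabla\xi_k$. Put
$$\Sigma=(P_k-P_{k+1})\Pi,\qquad\Sigma^\perp=(P_k-P_{k+1})(1-\Pi).$$
Both operators are nonnegative, and $\Sigma$ is the covariance of $\zeta$.

**Step 1. The slip.** The factor $e^{(s,\zeta)}$ shifts the mean of $\zeta$ to $\Sigma s$. Since $P_k-\Sigma=P_{k+1}+\Sigma^\perp$, the expectation equals
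$$e^{(s,\eta)-\frac12(s,P_{k+1}s)-\frac12(s,\Sigma^\perp s)-\alpha(1-\theta)|s|_1}\ \mathbb E\exp\tfrac\theta2\|\eta'+\zeta\|^2_{k,X},$$
where $\eta'=\eta-P_{k+1}s-\Sigma^\perp s$.

**Step 2. The Gaussian integral.** We have $\theta\Sigma\le\frac14\Gamma_k$. Integrate over $\zeta|_{X^{(k)}}$ and use $\det(1-S)^{-1/2}\le e^{\operatorname{tr}S}$ for $0\le S\le\frac12$. This gives
$$\mathbb E\exp\tfrac\theta2\|\eta'+\zeta\|^2_{k,X}\le\exp\Big\{\theta\,\mathbb E\|\zeta\|^2_{k,X}+\tfrac\theta2\|\eta'\|^2_{X^{(k)},\Gamma_k-\theta\Sigma}\Big\}.$$
Since $\Sigma\le\Gamma_k^2$, the expectation $\mathbb E\|\zeta\|^2_{k,X}$ can only increase if $\zeta$ is replaced by $\Gamma_k$ applied to white noise. Lemma 5.1(4) and the bound $O(\ell_k^{-d})$ on the kernel of $\Gamma_k$ then give $\mathbb E\|\zeta\|^2_{k,X}\le C|X|_k$.

**Step 3. The transversal part.** We have $P_k-P_{k+1}\le2(\Gamma_k-\Gamma_{k+1})$ and $\theta\le\frac14$. Hence
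$$\Gamma_k-\theta\Sigma\ge\Gamma_k'+\theta\Sigma^\perp .$$
For every $j$, we also have $-2(j,\Sigma^\perp s)-\theta(j,\Sigma^\perp j)\le\theta^{-1}(s,\Sigma^\perp s)$. By (4.2),
$$\tfrac\theta2\|\eta'\|^2_{X^{(k)},\Gamma_k-\theta\Sigma}\le\tfrac\theta2\|\eta-P_{k+1}s\|^2_{X^{(k)},\Gamma_k'}+\tfrac12(s,\Sigma^\perp s).$$
The last term cancels exactly against the corresponding term in Step 1. ∎

**Corollary 5.3.** *Let $\mathcal X$ be a compatible family of $k$-polymers with union $Z$, and let $G=\mathbb E_k\prod_{X\in\mathcal X}K(X)$. Then $G$ is $C^3$. For every $\gamma>\prod_X\varkappa^{|X|_k}\|K(X)\|_{k,X}$ there are $c_s\ge0$ with $\sum_sc_s\le\gamma$ and*
$$|G|_{k,Z,\varphi}\le\sum_sc_s\,\tilde w_k(Z,s,\varphi).$$
*In particular, $|G|_{k,Z,0}\le\prod_X\varkappa^{|X|_k}\|K(X)\|_{k,X}$.*

*Proof.* Multiply the majorants of the $K(X)$, using Lemma 5.1(1) and (2). Then apply Lemma 5.2 and (5.1). The majorants are convex in $\varphi$. Their supremum over a cube of fields is thus bounded by a finite sum of their values at the vertices. This justifies differentiation under the expectation. ∎

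## 6. Smoothness

We prove Proposition 4.3. Write $\ell=\ell_{k+1}$ and $\eta=\nabla\varphi$. Corollary 5.3 and translation invariance give $|\lambda_k(K)|\le\ell_k^{-d}\|K\|_k$ and
$$|F_x|_{k+1,\{x\},\varphi}\le\ell_k^{-d}\|K\|_k\big(1+\|\eta\|_{k+1,\{x\}}\big). \tag{6.1}$$

Partition $\mathbb T$ into rectangular blocks with sides in $[\ell,2\ell)$. Call two blocks adjacent if their distance is at most $R\ell$. The adjacency graph has bounded degree.

**Step 1. A single term.** Fix a pair $(\nu,\mathcal X)$ contributing to $U$. For each block $B$ meeting $\operatorname{supp}\nu$ put
$$S_B=B\cap\operatorname{supp}\nu,\qquad\nu(B)=\sum_{x\in B}\nu_x,\qquad t_B=1+\|\eta\|_{k+1,S_B}.$$
For every slip $s$,
$$t_B\le2+\|\eta-P_{k+1}s\|^2_{k+1,S_B}+\|P_{k+1}s\|_{k+1,S_B}.$$

Colour the adjacency graph properly with boundedly many colours, and apply Lemma 5.1(2) within each colour. This shows that the middle terms sum to at most $C\|\eta-P_{k+1}s\|^2_{k+1,U}$. For the last terms, split $s$ into fields supported at single sites. Each of these affects boundedly many blocks. By Lemma 5.1(3), the last terms sum to at most $C|s|_1$.

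Now use $t^i\le i!\,(c\delta_k)^{-i}e^{c\delta_kt}$ with $c$ small. Since
$$\log\big(w_{k+1}/w_{k+1}^{\theta_k}\big)(U,s,\varphi)=\delta_k\big(\tfrac12\|\eta-P_{k+1}s\|^2_{k+1,U}+\alpha|s|_1\big),$$
we obtain
$$w_{k+1}^{\theta_k}(U,s,\varphi)\prod_Bt_B^{\nu(B)}\le w_{k+1}(U,s,\varphi)\prod_B\nu(B)!\,(C/\delta_k)^{\nu(B)} .$$
Combine this with (6.1), (5.1) and Corollary 5.3. The $\|\cdot\|_{k+1,U}$ norm of the term $(\nu,\mathcal X)$ is at most
$$\prod_{X\in\mathcal X}\varkappa^{|X|_k}\|K(X)\|_{k,X}\ \prod_B\frac{\nu(B)!}{\prod_{x\in B}\nu_x!}\Big(\frac{C_L\|K\|_k}{\delta_k\ell^d}\Big)^{\nu(B)} . \tag{6.2}$$

**Step 2. Summation.** The set $\mathcal B$ of blocks meeting $U$ is connected, and $|U|_{k+1}\le4^d\,\#\mathcal B$. There is a constant $C_*$ such that at most $C_*^{\,i}$ connected sets of $i$ blocks contain a given block. Put $\Lambda=2e^2C_*\mathsf A^{4^d}$. This number does not depend on $L$.

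Let $i(X)$ be the number of blocks meeting $\operatorname{lab}X$. Every block of $\mathcal B$ meets $\operatorname{supp}\nu$ or a label. Therefore
$$1\le\Lambda^{-\#\mathcal B}\prod_B\Lambda^{\nu(B)}\prod_{X\in\mathcal X}\Lambda^{i(X)} .$$
Multiply (6.2) by the right side, fix $\mathcal B$, and drop all other constraints on $(\nu,\mathcal X)$. By the multinomial theorem, the sum over $\nu$ on one block is at most
$$\sum_{i\ge0}(C_L\|K\|_k/\delta_k)^i .$$

By (4.1), $i(X)\le C(1+|X|_k/L)$. Hence $\Lambda^{i(X)}\le C\,2^{|X|_k}$ for large $L$. At most $C\ell^d\,2^{|X|_k}$ translations move $\operatorname{lab}X$ to a set that meets a given block $B$. Translation invariance and $\mathsf A=4\varkappa$ now give
$$\sum_{X:\ \operatorname{lab}X\cap B\ne\emptyset}\Lambda^{i(X)}\varkappa^{|X|_k}\|K(X)\|_{k,X}\le C_L\|K\|_k .$$
So the sum over $\mathcal X$ is at most $\exp(C_L\|K\|_k\,\#\mathcal B)$.

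If $\|K\|_k\le2c_L\delta_k$ with $c_L$ small, the two sums together contribute at most $e^2$ per block. There are at most $(n/\ell)^d$ blocks, so
$$\|\mathbf T_k(K)\|_{k+1}\le\sum_{i\ge1}\big(C_*\mathsf A^{4^d}e^2/\Lambda\big)^i=1 .$$

**Step 3. Holomorphy.** Each term of (4.3) is a continuous homogeneous polynomial in $K$, of positive degree. We have bounded the sum of their norms on the ball of radius $2c_L\delta_k$. Thus $\mathbf T_k$ is holomorphic there. Cauchy's inequality gives $\|D^2\mathbf T_k\|\le C_L\delta_k^{-2}$ on the ball of half the radius. The estimate for $\mathbf N_k$ follows. ∎

## 7. Linearisation of the Renormalisation Map

We prove Proposition 4.4. The linear part of (4.3) assigns $G_X$ to each large polymer $X$. To $\{x\}$ it assigns
$$\sum_{X\text{ small},\ x_X=x}\big(G_X(\varphi)-G_X(0)-DG_X(0)\varphi\big).$$

For a small polymer $X$ and a tilt $u$, let $\varphi_u$ be any field with $\nabla\varphi_u=\bar u$ on $X^{(k)}$. Such a field exists because $X^{(k)}$ does not wind around the torus. Define
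$$(\mathbf B_kK)(u)=\sum_{X\text{ small},\ x_X=0}D^2G_X(0)(\varphi_u,\varphi_u),\qquad\mathbf C_kK=D\mathbf T_k(0)K-h_{\mathbf B_kK}.$$

### 7.1. Contractivity of $\mathbf C_k$

**Lemma 7.1.** *Let $X$ be small, $x=x_X$ and $t=|X|_k$. Write $\varphi^x=\varphi_u$ with $u=\nabla\varphi(x)^\circ$. Then for all fields $\eta$ and $\varphi$,*
$$\|\eta\|_{k,X}\le\vartheta\,\|\eta\|_{k+1,\{x\}},\qquad\|\nabla\varphi-\nabla\varphi^x\|_{k,X}\le\frac{t\vartheta}L\,\|\nabla\varphi\|_{k+1,\{x\}},$$
*where $\vartheta=Ct^{1/2}L^{-d/2}$.*

*Proof.* Replace $\eta$ by the minimiser in (4.2) for the set $\{x\}^{(k+1)}$, and normalise it so that $(\eta,\Gamma_{k+1}^{-1}\eta)=1$. Write $\eta(y)=\sum_p\hat\eta(p)e^{ip\cdot y}$. Cauchy–Schwarz and Proposition 4.1(2) give
$$\sum_p|p|^i|\hat\eta(p)|\le C\ell_{k+1}^{-d/2-i},\qquad i=0,1. \tag{7.1}$$

Split $\eta=\eta^<+\eta^>$ at $|p|=1/\ell_k$. The high frequencies satisfy
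$$\|\eta^>\|^2_{k,X}\le(\eta^>,\Gamma_k^{-1}\eta^>)\le CL^{-2d-2}.$$
Let $V$ be as in Lemma 5.1(4). Its diameter is at most $Ct\ell_k$. For $y\in V$, (7.1) and Proposition 4.1(2) give
$$|\Gamma_k^{-1}\eta^<(y)|\le C\ell_{k+1}^{-d/2},\qquad|\Gamma_k^{-1}\eta^<(y)-\eta(x)|\le Ct\ell_k\sum_p|p||\hat\eta(p)|\le\frac{Ct}L\,\ell_{k+1}^{-d/2}.$$
Lemma 5.1(4), applied to $\Gamma_k^{-1}\eta^<$, proves the first inequality.

Now suppose that $\eta=\nabla\varphi$ on $\{x\}^{(k+1)}$. Write each $\nabla_y\varphi(x)$ as a sum along a lattice path. This expresses $\eta(x)-\bar u$ through boundedly many differences $\eta(x')-\eta(x)$ with $|x'-x|\le C$. By (7.1),
$$|\eta(x)-\bar u|\le C\ell_{k+1}^{-d/2-1}.$$
Since $\Gamma_k$ fixes constant fields, Lemma 5.1(4) applied to $\Gamma_k^{-1}\eta^<-\bar u$ proves the second inequality. ∎

**Small polymers.** Keep the notation of the lemma. Take $L$ so large that $\vartheta\le\frac12$ for all small $X$. Put
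$$y=\|\nabla\varphi\|_{k+1,\{x\}},\qquad y_s=\|\nabla\varphi-P_{k+1}s\|_{k+1,\{x\}} .$$
Since $\Gamma_k'\ge\frac12\Gamma_k$, the lemma gives $\|\nabla\varphi-P_{k+1}s\|^2_{X^{(k)},\Gamma_k'}\le\frac12y_s^2$. Hence
$$\tilde w_k(X,s,\varphi)\le e^{-y_s^2/32}\,w_{k+1}^{\theta_k}(\{x\},s,\varphi).$$
By Lemma 5.1(3), $1+y\le(1+y_s)(1+C\ell_{k+1}^{-d/2}|s|_1)$. For large $L$ we have $3C\ell_{k+1}^{-d/2}\le\alpha\delta_k$ for all $k\ge0$. It follows that
$$(1+y)^3\,\tilde w_k(X,s,\varphi)\le Cw_{k+1}(\{x\},s,\varphi),\qquad(1+y)^3\le Cw_{k+1}(\{x\},0,\varphi). \tag{7.2}$$

Let $T_2G_X$ be the second order Taylor polynomial of $G_X$ at $0$. Taylor's formula for $G_X$ and its first two derivatives, together with Lemma 7.1, yields
$$|G_X-T_2G_X|_{k+1,\{x\},\varphi}\le C\vartheta^3(1+y)^3\sup_{0\le\tau\le1}|G_X|_{k,X,\tau\varphi}.$$
By convexity and (5.1), $\tilde w_k(X,s,\tau\varphi)\le1+\tilde w_k(X,s,\varphi)$. Corollary 5.3 and (7.2) therefore give
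$$\|G_X-T_2G_X\|_{k+1,\{x\}}\le C\vartheta^3\varkappa^t\|K(X)\|_{k,X}.$$

The rest of the contribution of $X$ to $\mathbf C_kK(\{x\})$ is the quadratic form
$$\tfrac12D^2G_X(0)(\varphi-\varphi^x,\varphi+\varphi^x).$$
By Lemma 7.1, Corollary 5.3 and (7.2), its norm is at most $CtL^{-1}\vartheta^2\varkappa^t\|K(X)\|_{k,X}$.

Since $3d/2\ge d+1$, the two contributions together are bounded by
$$Ct^2L^{-d-1}\varkappa^t\|K(X)\|_{k,X}\le CL^{-d-1}\mathsf A^t\|K(X)\|_{k,X}.$$
We have $|\{x\}|_{k+1}\le3^d$, and the normalisation of $\|\cdot\|_{k+1}$ adds a factor $L^d$. So small polymers contribute at most $CL^{-1}\|K\|_k$ to $\|\mathbf C_kK\|_{k+1}$.

**Large polymers.** By (4.1), $\mathsf A^{|X|_{k+1}}\le C\,2^{|X|_k}$ for large $L$. Corollary 5.3 and (5.1) give
$$\mathsf A^{|X|_{k+1}}\|G_X\|_{k+1,X}\le C\,2^{-|X|_k}\mathsf A^{|X|_k}\|K(X)\|_{k,X}.$$
Since $|X|_k>\sqrt L$, large polymers contribute at most $CL^d2^{-\sqrt L}\|K\|_k$. Thus $\|\mathbf C_k\|\le\frac18$ for large $L$.

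### 7.2. Bounds on $\mathbf B_k$ and $h_{q'}$

Lemma 5.1(4) gives $\|\bar u\|^2_{k,X}\le C\ell_k^d|X|_k|u|^2$. With Corollary 5.3 this yields $|\mathbf B_kK|\le C\|K\|_k$.

Lemma 5.1(3), used with the weight for $s=0$, gives $\|h_{q'}\|_k\le C|q'|$.

Singletons are small, and $\mathbb E_kh_{q'}(\{x\})$ differs from $h_{q'}(\{x\})$ by a constant. Hence $\mathbf B_kh_{q'}=q'$ and $\mathbf C_kh_{q'}=0$. ∎

## 8. Fine Tuning of the Initial Conditions

### 8.1. The first and last integrations

We prove Proposition 4.5.

**Step 1. A bound by slips.** Let $z,z'\in\mathcal G$ with $|z'|\le\alpha$, and let $\sigma$ be a point of $(\mathbb Z^m)^Y$ nearest to $z$. Then
$$|\mathcal K(z+z')|\le C\|\mathcal K\|_*\,e^{|z|^2/2-2\alpha|z|}\le C\|\mathcal K\|_*\,e^{(\sigma,z)-|\sigma|^2/2-2\alpha|\sigma|}.$$
Consequently, whenever $|z'_x|\le\alpha$ for all $x\in X$,
$$\prod_{x\in X}|\mathcal K(\nabla\varphi(x)+z'_x)|\le(C\|\mathcal K\|_*)^{\#X}\sum_{\operatorname{supp}s\subset X}e^{-\alpha|s|_1}\,w_{-1}(X,s,\varphi).$$
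By Lemma 5.2 and (5.1), applying $\mathbb E_{-1}$ gives the bound
$$\Psi_X(\varphi):=(C\|\mathcal K\|_*)^{\#X}\sum_{\operatorname{supp}s\subset X}e^{-\alpha|s|_1}\,w_0(X,s,\varphi).$$
Here $\sum_se^{-\alpha|s|_1}\le C^{\#X}$.

**Step 2. Derivatives.** Put $V=X\cup(X+Y)$. The covariance of $\xi_{-1}|_V$ is at least $c$. Moving a shift $\psi$ into the Gaussian density shows that $I(\mathcal K,v)(X,\varphi+\psi)$ is entire in $\psi\in(\mathbb C^m)^V$. The imaginary part of $\psi$ multiplies the modulus of the density by at most $\exp(C\|\operatorname{Im}\psi\|^2_{\ell^2(V)})$. So Step 1 bounds this function by $C\Psi_X(\varphi)$ for $\|\psi\|_{\ell^2(V)}\le c$ and $|v|\le c$.

Let $\dot\varphi$ satisfy $\max_X|\nabla\dot\varphi|\le1$. Consider the graph on $V$ with edges $\{x,x+y\}$, $x\in X$, $y\in Y$. Subtracting a constant from $\dot\varphi$ on each component does not change $\nabla\dot\varphi|_X$. In this way we can arrange $\|\dot\varphi\|_{\ell^2(V)}\le C(\#X)^{3/2}$. By Cauchy's inequalities, any $j$-th derivative in such directions is bounded by
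$$C_j(\#X)^{3j/2}\,\Psi_X(\varphi). \tag{8.1}$$

With Lemma 5.1(3) this gives $\|I(\mathcal K,v)(X)\|_{0,X}\le(C\|\mathcal K\|_*)^{\#X}$. There are at most $n^dC^i$ polymers with $i$ sites, and $|X|_0\le3^d\,\#X$. Since $I$ is a polynomial in $\mathcal K$, part 1 follows.

**Step 3. The tilt.** Let $\tilde I$ agree with $I$ on polymers with $\#X\le n/(10R)$ and vanish on the others. Then $\|I-\tilde I\|_0\le Ce^{-cn}$. On the retained polymers, every constant field $\bar v$ is the gradient of a field. So (8.1) also bounds all mixed derivatives in $\varphi$ and $v$. This proves part 2.

**Step 4. The last integration.** We have $|X|_N\le(n/\ell_N)^d\le C_L$. Corollary 5.3 gives
$$|(\mathbb E_N\Xi_N(K))(0)-1|\le\exp\Big(\sum_X\varkappa^{|X|_N}\|K(X)\|_{N,X}\Big)-1\le C_L\|K\|_N .$$
This proves part 3. ∎

### 8.2. The choice of $q$

We begin the proof of Theorem 4.6. Since $g=g_q\,e^{q(z^\circ)/2}$,
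$$\big\|\mathcal K_{q,f}-\big(\tfrac12q(z^\circ)+c_q-1\big)\big\|_*\le C(\varepsilon+|q|^2).$$
In particular $\|\mathcal K_{q,f}\|_*\le C(\varepsilon+|q|)$. By the definition of $c_q$, the operator $\mathbb E_{-1}$ maps the subtracted polynomial to $h_q(\{x\})$. By Proposition 4.5, the functional $J_0:=I(\mathcal K_{q,f},0)-h_q$ therefore satisfies
$$\|J_0\|_0\le C(\varepsilon+|q|^2).$$

By Proposition 4.4, the sequence $K_k=h_{q_k}+J_k$, with $q_0=q$, is a trajectory of the maps $\mathbf T_k$ provided that
$$J_{k+1}=\mathbf C_kJ_k+\mathbf N_k(h_{q_k}+J_k), \tag{8.2}$$
$$q_{k+1}=q_k+\mathbf B_kJ_k . \tag{8.3}$$

Let $\mathcal D$ be the set of sequences $(q_k)_{k\ge0}$ of real forms with $|q_k|\le M'\varepsilon4^{-k}$, where $M'$ is chosen below. It is a compact convex subset of $\ell^1$. Given a sequence in $\mathcal D$, take $q=q_0$ in all definitions and define $J_k$ by (8.2).

*Bounds.* There is a constant $M$, independent of $M'$, such that $\|J_0\|_0\le M\varepsilon$ once $\varepsilon$ is small in terms of $M'$. By induction,
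$$\|J_k\|_k\le M\varepsilon4^{-k}\qquad(k\le N).$$
Indeed, the right side of (8.2) has norm at most
$$\tfrac18M\varepsilon4^{-k}+C_L(M+M')^2\varepsilon^2\delta_k^{-2}16^{-k}.$$
The sequence $\delta_k^{-2}4^{-k}$ is bounded, so this is at most $M\varepsilon4^{-k-1}$ for small $\varepsilon$.

*Independence of the volume.* Formula (4.3) for $U$ involves only polymers with $X^{(k)}\subset U^{(k+1)}$. The covariance kernels have finite range and do not depend on $n$. By induction, $J_k(X)$ is the same function on all tori with $N\ge k$ and $n\ge4\operatorname{diam}X^{(k)}$. Hence $\mathbf B_kJ_k$ and $\lambda_k(K_k)$ are the same on all tori with $N>k$. They are thus defined for every $k\ge0$.

*Continuity.* Fix such a torus. We claim that $D^iJ_k(X,\varphi)$, $i\le3$, is jointly continuous in $\varphi$ and $(q_0,\dots,q_k)$. For $k=0$, write the expectation using the nondegenerate density of $\xi_{-1}$. For the induction step, realise $\xi_k$ as $\mathscr C_k^{1/2}$ applied to a fixed white noise.

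In both cases, Lemma 5.1(5) bounds the integrands by a multiple of $\exp\frac12(\nabla\varphi,P_k^{-1}\nabla\varphi)$. The covariance of $\nabla\xi_k$ is at most $P_k-P_{k+1}$. On the fixed torus this is strictly smaller than $P_k$, uniformly in $q$. So the integrands are uniformly integrable, and the claim follows. In particular, each $\mathbf B_kJ_k$ is continuous on $\mathcal D$.

*The fixed point.* Define
$$\tilde q_k=-\sum_{j\ge k}\mathbf B_jJ_j .$$
These forms are real and satisfy $|\tilde q_k|\le CM\varepsilon4^{-k}$. Choose $M'=CM$. Then $(q_k)\mapsto(\tilde q_k)$ is a continuous map of $\mathcal D$ into itself. By Schauder's theorem it has a fixed point, and a fixed point satisfies (8.3). We obtain one form $q$, with $|q|\le C\varepsilon$, such that on every torus the trajectory starting at $K_0=I(\mathcal K_{q,f},0)$ satisfies
$$\|K_k\|_k\le C\varepsilon4^{-k}. \tag{8.4}$$

### 8.3. Perturbations of the tuned trajectory

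Keep $q$ fixed, and put $\gamma_k=c'_L(k+2)^{-5}$ with $c'_L$ small. Let $k\le N$, and let $K'_0\in\mathbf M_0$ satisfy $\|K'_0-K_0\|_0<\gamma_k$. Solve (8.2) and (8.3) forwards, starting from $q'_0=q$ and $J'_0=K'_0-h_q$. Write $K'_i=h_{q'_i}+J'_i$ and $e_i=\|J'_i-J_i\|_i$.

We claim that $\sum_{i\le j}e_i\le2e_0$ for all $j\le k$. Suppose this holds for some $j<k$. By (8.3), $\|K'_i-K_i\|_i\le Ce_0$ for $i\le j$. So $K'_i$ lies in the ball of Proposition 4.3, and by (8.4),
$$e_{i+1}\le\tfrac18e_i+C_L\delta_i^{-2}(\varepsilon4^{-i}+e_0)\,e_0 .$$
Summing over $i\le j$ gives
$$\sum_{i\le j+1}e_i\le\tfrac54e_0+C_L\big(\varepsilon+(k+2)^5e_0\big)e_0\le2e_0,$$
if $\varepsilon$ and $c'_L$ are small. This proves the claim.

Thus $K'_k$ is a holomorphic function of $K'_0$ on the ball of radius $\gamma_k$, and $\|K'_k\|_k\le C(\varepsilon+\gamma_k)$ there. By Propositions 4.2 and 4.5(3), on the ball of radius $\gamma_N$ we have
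$$\mathcal F_n(K'_0)=\sum_{k<N}\lambda_k(K'_k)+n^{-d}\log\big(\mathbb E_N\Xi_N(K'_N)\big)(0).$$
The argument of the logarithm lies within $\frac12$ of $1$, and we use the principal branch.

Count the last term as the term with $k=N$. The $k$-th term is holomorphic on the ball of radius $\gamma_k$ and is bounded there by $C\ell_k^{-d}$. Cauchy's inequalities give
$$\|D^j\mathcal F_n\|\le C_j\sum_{k\ge0}\ell_k^{-d}\gamma_k^{-j}<\infty$$
on the ball of radius $\gamma_N/2\ge c_L(\log n)^{-5}$.

Finally, put $\lambda=\sum_{k\ge0}\lambda_k(K_k)$. This number does not depend on $n$, and
$$|\mathcal F_n(K_0)-\lambda|\le C\ell_N^{-d}\le C_Ln^{-d}.$$
This completes the proof of Theorem 4.6. ∎

## Appendix A. Construction of the Finite Range Decomposition

**The operator.** Put $(\operatorname{curl}\eta)_{y,y'}=\nabla_y\eta_{y'}-\nabla_{y'}\eta_y$, and define
$$\mathscr A=\nabla^*\nabla,\qquad\mathscr L=\nabla\nabla^*+\operatorname{curl}^*\operatorname{curl}.$$
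Since $\operatorname{curl}\nabla=0$, we have $\mathscr L\nabla=\nabla\mathscr A$. So the symmetric operator $\mathscr L$ commutes with $\Pi$.

The symbol of $\mathscr L$ is homogeneous of degree two in the vector $e(p)=(e^{ip\cdot y}-1)_{y\in Y}$. It is positive definite for every nonzero $e\in\mathbb C^Y$. Indeed, a vector annihilated by the symbol of $\operatorname{curl}$ has the form $e\otimes b$. It thus lies in the range of the symbol of $\nabla$, on which the symbol of $\nabla^*$ is injective. By compactness,
$$c|p|^2\le\hat{\mathscr L}(p)\le C|p|^2$$
uniformly in $q$. Fix $\mu\ge\|\mathscr L\|$, independent of $q$ and $n$.

**The polynomials.** Let $\mathsf T_j$ be the Chebyshev polynomials. For an integer $\ell\ge1$ put
$$\pi_\ell(\lambda)=\frac1{1+\ell^2\lambda}\Big(1+\frac{1-\mathsf T_{4\ell}(1-\lambda)}{\mathsf T_{4\ell}(1+\ell^{-2})-1}\Big).$$
The bracket vanishes at $\lambda=-\ell^{-2}$. So $\pi_\ell$ is a polynomial of degree less than $4\ell$, and $\pi_\ell(0)=1$.

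All derivatives of $\mathsf T_j$ at $1$ are nonnegative, with $\mathsf T_j'(1)=j^2$ and $\mathsf T_j''(1)=j^2(j^2-1)/3$. Hence $\mathsf T_{4\ell}(1+\ell^{-2})-1\ge56$. For $\lambda\in[0,1]$ and $t=\ell^2\lambda$, Markov's inequality gives
$$0\le1-\mathsf T_{4\ell}(1-\lambda)\le\min(2,16t).$$
Therefore
$$\frac1{1+t}\le\pi_\ell(\lambda)\le\frac{1+\frac12\min(1,t)}{1+t}\le\frac1{1+t/4}. \tag{A.1}$$
In particular, $0<\pi_{L\ell}\le\pi_\ell\le1$ on $[0,1]$ for $L\ge2$.

**Proof of Proposition 4.1.** Put $\chi_{-1}=1$ and $\chi_k(\lambda)=\pi_{\ell_k}(\lambda/\mu)^{d+1}$ for $k\ge0$. Define
$$\Gamma_k=\chi_k(\mathscr L),\qquad\mathscr C_k=\psi_k(\mathscr A),\qquad\psi_k(\lambda)=\frac{\chi_k(\lambda)^2-\chi_{k+1}(\lambda)^2}\lambda .$$
Parts 1 and 2 follow from (A.1).

Each $\psi_k$ is a polynomial that is nonnegative on $[0,\mu]$, and $\psi_{-1}\ge1/(5\mu)$ there. Together with $\mathscr L\nabla=\nabla\mathscr A$ and $\nabla\nabla^*=\mathscr L\Pi$, this gives part 3.

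Counting degrees gives part 4, with $R=16(d+1)\max_{y\in Y}|y|_\infty+3$. ∎

## Appendix B. Geometry of Coarse Graining

We prove (4.1) for $L\ge R+1$. Let $x,x'\in X$ have distance at least $\varrho$. A chain from $x$ to $x'$ visits every shell
$$\{y:iR\ell_k\le\operatorname{dist}(x,y)<(i+1)R\ell_k\},\qquad0\le i\le\varrho/(R\ell_k).$$
Points chosen in every second shell have disjoint $\ell_k$-neighbourhoods. So $X^{(k)}$ has at least $c\varrho\ell_k^{d-1}$ points within distance $\varrho+(R+1)\ell_k$ of $x$. This proves the bound on the diameter.

Next choose a maximal set of points of $X$ with mutual distances greater than $4\ell_{k+1}$, and let $i$ be their number. Maximality gives $|X|_{k+1}\le Ci$. If $i\ge2$, apply the preceding observation at each of these points with $\varrho=\ell_{k+1}$. The resulting balls are disjoint, so $|X|_k\ge ciL$. This proves the second bound. ∎

## References

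- [ABKM19] S. Adams, S. Buchholz, R. Kotecký, S. Müller, *Cauchy-Born rule from microscopic models with non-convex potentials*, arXiv:1910.13564.
- [AK23] S. Adams, A. Koller, *Characterising the infinite volume scaling limit of gradient models with non-convex energy*, arXiv:2306.12226.
- [AKM16] S. Adams, R. Kotecký, S. Müller, *Strict convexity of the surface tension for non-convex potentials*, arXiv:1606.09541.
- [AW19] S. Armstrong, W. Wu, *$C^2$ regularity of the surface tension for the $\nabla\phi$ interface model*, arXiv:1909.13325.
- [Bau13] R. Bauerschmidt, *A simple method for finite range decomposition of quadratic forms and Gaussian fields*, Probab. Theory Related Fields 157 (2013).
- [BK07] M. Biskup, R. Kotecký, *Phase coexistence of gradient Gibbs states*, Probab. Theory Related Fields 139 (2007), 1–39.
- [BS11] M. Biskup, H. Spohn, *Scaling limit for a class of gradient fields with nonconvex potentials*, Ann. Probab. 39 (2011).
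- [Bry09] D. Brydges, *Lectures on the renormalisation group*, in Statistical Mechanics, IAS/Park City Math. Ser. 16, AMS, 2009.
- [BrS12] D. Brydges, T. Spencer, *Fluctuation estimates for sub-quadratic gradient field actions*, J. Math. Phys. 53 (2012).
- [BY90] D. Brydges, H.-T. Yau, *Grad $\varphi$ perturbations of massless Gaussian fields*, Comm. Math. Phys. 129 (1990), 351–392.
- [BCS26] S. Buchholz, C. Cotar, F. Schweiger, *Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field*, arXiv:2608.14526.
- [CD12] C. Cotar, J.-D. Deuschel, *Decay of covariances, uniqueness of ergodic component and scaling limit for a class of $\nabla\phi$ systems with non-convex potential*, Ann. Inst. H. Poincaré Probab. Statist. 48 (2012), 819–853.
- [CDM09] C. Cotar, J.-D. Deuschel, S. Müller, *Strict convexity of the free energy for a class of non-convex gradient models*, Comm. Math. Phys. 286 (2009), 359–376.
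- [Dac08] B. Dacorogna, *Direct Methods in the Calculus of Variations*, 2nd ed., Springer, 2008.
- [DGI00] J.-D. Deuschel, G. Giacomin, D. Ioffe, *Large deviations and concentration properties for $\nabla\varphi$ interface models*, Probab. Theory Related Fields 117 (2000), 49–111.
- [Dim09] J. Dimock, *Infinite volume limit for the dipole gas*, arXiv:0812.1765.
- [FS97] T. Funaki, H. Spohn, *Motion by mean curvature from the Ginzburg-Landau $\nabla\varphi$ interface model*, Comm. Math. Phys. 185 (1997), 1–36.
- [Hil20] S. Hilger, *Scaling limit and strict convexity of free energy for gradient models with non-convex potential*, arXiv:2005.12973.
- [Ye18] Z. Ye, *Models of gradient type with sub-quadratic actions*, arXiv:1807.00258.
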